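\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dev}{dev}
\newcommand{\SO}{\mathrm{SO}(2)}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Polyhedra with many faces]{The isoperimetric problem for polyhedra with many faces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the least isoperimetric quotient of a convex polyhedron with $n$ faces is $36\pi+20\sqrt3\pi^2/n+\Theta(n^{-3/2})$, and that every optimal polyhedron has $\Theta(\sqrt n)$ faces which are not hexagons. In particular, Goldberg's conjecture of 1935, according to which optimal polyhedra are fullerenes, fails for every large $n$. We obtain error terms of the same order for optimal quantisation on the sphere and for the mean width of inscribed polyhedra, and we improve the error term in Fejes T\'oth's bound for the Tammes problem. The lower bounds use cut-off regions which resemble the moats of Nicodemos and Stehl\'ik [European J.\ Combin.\ 67 (2018) 208--221].
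\end{abstract}

\maketitle

\section{Introduction}

The \emph{isoperimetric quotient} of a convex polyhedron with surface area $A$ and volume $V$ is $A^3/V^2$. We write $q_n$ for its least value over all convex polyhedra with $n$ faces, and call a polyhedron \emph{optimal} if it attains this value. The study of $q_n$ goes back to Steiner, Lindel\"of and Minkowski. An inequality stated by Goldberg~\cite{Gol35} and proved by L.~Fejes T\'oth~\cite{FT48} is sharp for $n=4,6,12$, and for large $n$ it gives
\begin{equation}\label{eq:FT}
  q_n\geq 36\pi+\frac{20\sqrt3\,\pi^2}{n}+O(n^{-2}).
\end{equation}
The coefficient of $1/n$ is best possible~\cite{Gru91}. B\"or\"oczky~\cite{Bor00} and Gruber~\cite{Gru02} estimated the remainder, but to our knowledge its order of magnitude has remained open.

A second question concerns the shape of optimal polyhedra. Goldberg~\cite{Gol35} conjectured that they are \emph{medial}. For large $n$ this means that they are fullerenes: all vertices have degree $3$, twelve faces are pentagons, and the others are hexagons. The stability results of Gruber~\cite{Gru01} and G.~Fejes T\'oth~\cite{GFT01} show that almost all faces are close to regular hexagons. However, computations of Schoen~\cite{Sch86} cast doubt on the conjecture. For the related problem of repelling particles on a sphere, continuum theory~\cite{BNT00} and experiments~\cite{Bau03} indicate that the number of irregular cells grows like $\sqrt n$. We answer both questions.

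\begin{theorem}\label{thm:main}
There are constants $c,C>0$ such that, for all sufficiently large $n$,
\[
  c\,n^{-3/2}\leq q_n-36\pi-\frac{20\sqrt3\,\pi^2}{n}\leq C\,n^{-3/2},
\]
and every optimal polyhedron with $n$ faces has between $c\sqrt n$ and $C\sqrt n$ faces which are not hexagons. In particular, no optimal polyhedron is medial when $n$ is large.
\end{theorem}

Our argument has a parallel in the work of Nicodemos and Stehl\'ik~\cite{NS18}, who built on~\cite{FKS12}. They view a triangulation of the sphere as a surface which is flat away from its irregular vertices, and surround the set $T$ of odd-degree vertices by moats. The area of a moat grows quadratically with its width, so moats of total area $A$ have total width $O(\sqrt{|T|A})$. This width bounds the cost of removing a parity obstruction.

A similar comparison of width and area arises here for a different obstruction: the sphere carries no parallel field of lattice directions. We place moats around the set $T$ of vertices of degree other than $6$, and allow them a total area comparable to the distortion $E$ of the triangulation. We then show that their total width $\sqrt{|T|E}$ is at least a constant times $\sqrt n$. The step performed in~\cite{NS18} by a min--max theorem for $T$-joins is performed here by a Cauchy integral.

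Section~\ref{sec:prelim} fixes the notation and states the results we quote. The moat inequality is proved in Section~\ref{sec:moats}, and Section~\ref{sec:nets} constructs point sets for which it is tight. In Section~\ref{sec:proof} we relate distortion to surface area and prove Theorem~\ref{thm:main}. Section~\ref{sec:consequences} treats three other extremal problems on the sphere, and Section~\ref{sec:conclusion} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

Let $S=S_R$ be the sphere of radius $R$, with geodesic distance $d$ and discs $B(x,r)$. Let $\Lambda=\ZZ+e^{i\pi/3}\ZZ$ be the unit triangular lattice. Its Voronoi cells are regular hexagons of inradius $1/2$ and area $a_0=\sqrt3/2$. In a stereographic coordinate $z\in\CC$, the metric of $S$ is $\lambda|dz|$, where
\[
  \lambda(z)=\bigl(1+|z|^2/(4R^2)\bigr)^{-1}.
\]

A finite set $P\subset S$ is a \emph{$(\delta,\rho)$-net} if its points are at distance at least $\delta$ from each other and every point of $S$ is within distance $\rho$ of $P$. When we speak of a \emph{net}, the numbers $\delta,\rho>0$ are fixed and $R$ is large in terms of them. The letters $c,C$ and all implied constants are positive, may depend on $\delta$ and $\rho$, and may change from line to line. An expression $\Theta(\cdot)$ always denotes a positive quantity.

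A net has $O(R^2)$ points, and its Voronoi cells are convex spherical polygons of bounded diameter. Two points of $P$ are \emph{neighbours} if their cells intersect; each point has $O(1)$ neighbours. We let $k(P)$ be the number of cells which are not hexagons, and define the \emph{distortion} of $P$ as
\[
  E(P)=\sum_{\{p,q\}\text{ neighbours}}\bigl(d(p,q)-1\bigr)^2 .
\]

Central projection to the tangent plane at $x$ takes geodesics to lines. Within a bounded distance of $x$, it changes lengths and areas by a factor $1+O(R^{-2})$. Summed over a net, such errors amount to $O(1)$. We write $\Pi_p$ for the projection of the cell of $p$ to the tangent plane at $p$, with $p$ as the origin, and $j_p$ for its number of sides.

A \emph{Delaunay triangulation} $K$ of $P$ is obtained by triangulating the faces of the convex hull of $P$ with diagonals, and projecting radially to $S$. It has $2|P|-4$ triangles, and its edges join neighbours. The triangles have sides at least $\delta$ and circumradius at most $\rho$, so their angles are bounded away from $0$. We let $T$ be the set of vertices of $K$ whose degree is not $6$.

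\begin{lemma}\label{lem:euler}
Every net $P$ satisfies $\sum_{p\in P}(6-j_p)\geq12$ and $1\leq|T|\leq4k(P)$. Moreover,
\begin{equation}\label{eq:count}
  \bigl|\area(S)-a_0|P|\bigr|\leq C\bigl(R\sqrt{E(P)}+1\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Euler's formula gives $\sum_p(6-\deg_Kp)=12$, so $T\neq\emptyset$. The edges of $K$ other than the diagonals are dual to the sides of the cells. Hence, if there are $D$ diagonals, then $12+2D=\sum_p(6-j_p)\leq3k(P)$, and $|T|\leq k(P)+2D\leq4k(P)$.

A triangle of $K$ with sides $\ell_1,\ell_2,\ell_3$ has area $a_0/2+O(\sum_i|\ell_i-1|+R^{-2})$. Summing and applying the Cauchy--Schwarz inequality gives~\eqref{eq:count}.
\end{proof}

We quote three results. The first two can be found in~\cite{FT72}; for the first, see also~\cite{Gru07}.

\begin{lemma}[Lindel\"of]\label{lem:lindelof}
Among convex polyhedra with a given set of outer face normals, the isoperimetric quotient is minimised exactly by those circumscribed about a ball.
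\end{lemma}

\begin{lemma}[L.~Fejes T\'oth]\label{lem:moment}
If $\Pi$ is a convex polygon in the plane with $j$ sides and area $a$, then
\[
  \int_\Pi|x|^2\,dx\geq\gamma_ja^2,\qquad\text{where}\quad
  \gamma_j=\frac1{2j}\Bigl(\cot\frac\pi j+\frac13\tan\frac\pi j\Bigr).
\]
Equality holds if and only if $\Pi$ is regular and centred at the origin.
\end{lemma}

\begin{lemma}[Friesecke, James and M\"uller~{\cite[Theorem~3.1]{FJM02}}]\label{lem:FJM}
There is an absolute constant $C$ such that, for every disc $B$ in the plane and every Lipschitz map $\Phi\colon B\to\mathbb R^2$, some $U\in\SO$ satisfies
\[
  \int_B|\nabla\Phi-U|^2\leq C\int_B\dist(\nabla\Phi,\SO)^2 .
\]
\end{lemma}

\section{Flat patches and moats}\label{sec:moats}

Fix a net $P$ with a Delaunay triangulation $K$. A \emph{patch} is an open disc in $S$ which avoids $T$. We first lay the patches out in the plane, using the flat structure of an equilateral triangulation (see~\cite{Thu98}).

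\begin{lemma}\label{lem:develop}
Each patch carries a Lipschitz map $\Phi$ to $\CC$, in such a way that the following hold.
\begin{enumerate}
\item Where two patches overlap, their maps are locally related by $\Phi'=\zeta\Phi+\text{\rm const}$, with $\zeta^6=1$.
\item The distance $e(x)$ from $d\Phi_x$ to the set of orientation-preserving linear isometries satisfies $e\leq C$ and $\int_Se^2\leq C(E(P)+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace each triangle of $K$ by a unit equilateral triangle, and call the resulting oriented surface $|K|$. Map each spherical triangle radially to the flat triangle with the same vertices, and then affinely to the corresponding triangle of $|K|$. This defines a homeomorphism $S\to|K|$. The affine map depends smoothly on the side lengths $\ell_i$, which range over a compact family of non-degenerate triangles. So the differential of the homeomorphism is within $C(\sum_i|\ell_i-1|+R^{-2})$ of an orientation-preserving isometry.

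Every point of $|K|\setminus T$ has a neighbourhood with an oriented isometric chart in $\CC$ which takes triangles into triangles of $\Lambda$. Such a chart is unique up to a map $z\mapsto\zeta z+\text{const}$ with $\zeta^6=1$. Since a patch is simply connected, one chart can be continued over the whole of its image in $|K|$. Let $\Phi$ be the composition of this continuation with the homeomorphism. Then (1) is clear, and (2) follows by summing over the triangles.
\end{proof}

By (1), the sixth power of the derivative of $\Phi$ is globally defined. It is the order parameter used in the physics of planar crystals~\cite{NH79}. We shall smooth it and cut it off inside moats around $T$. If the moats have small total width, the result is almost holomorphic. Its modulus is close to $\lambda^6$, which has a strict maximum at the origin, and these two facts are incompatible. Related rigidity estimates for crystals with defects appear in~\cite{MSZ14,LL16}.

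\begin{theorem}\label{thm:moats}
Every net $P$ on $S_R$ satisfies
\[
  k(P)\,\bigl(E(P)+1\bigr)\geq cR^2 .
\]
In particular, $k(P)+E(P)\geq cR$.
\end{theorem}

\begin{proof}
Put $m=|T|$ and $E=E(P)+1$. By Lemma~\ref{lem:euler}, it suffices to prove that $mE\geq cR^2$, and we may assume that $E\leq R^2/100$. Let
\[
  s=\sqrt{E/m}\leq R/10.
\]
We work in the coordinate $z$; for the rest of this proof, distances, discs and areas are Euclidean. Let $D=B(0,R)$. On $B(0,2R)$ we have $1/2\leq\lambda\leq1$ and $|\nabla\lambda|\leq C/R$.

The \emph{moat} around a vertex $v\in T$ is the disc $B(v,3s)$. The moats have total area $O(ms^2)=O(E)$ and total width $O(ms)=O(\sqrt{mE})$. Let $\chi(z)$ be the number $\dist(z,T)/s-2$, truncated to lie in $[0,1]$. Then $\chi=1$ outside the moats, $\chi=0$ within distance $2s$ of $T$, and
\begin{equation}\label{eq:chi}
  \area\{\chi<1\}\leq CE,\qquad\int|\nabla\chi|\leq Cms .
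\end{equation}

Fix a smooth probability density supported in the unit disc, and let $\vartheta$ be its rescaling to $B(0,s)$. Near a point $z\in D$ with $\dist(z,T)>s$, define
\[
  F=\vartheta*\partial\Phi,\qquad G=\vartheta*\db\Phi ,
\]
where $\partial,\db$ are the usual complex derivatives. These functions are smooth and bounded by $C$, they are determined up to a common sixth root of unity, and $\db F=\partial G$. Set
\[
  \eps(z)^2=\frac1{s^2}\int_{B(z,s)}e^2+\frac{s^2}{R^2}.
\]
Since $s^2\leq E$, Lemma~\ref{lem:develop} gives $\int_D\eps^2\leq CE$. Apply Lemma~\ref{lem:FJM} to $\Phi/\lambda(z)$ on $B(z,s)$. We obtain a complex number $u$ of modulus $1$ such that both $\partial\Phi-\lambda(z)u$ and $\db\Phi$ have mean square at most $C\eps(z)^2$ on this disc. As $|\vartheta|\leq Cs^{-2}$, $|\nabla\vartheta|\leq Cs^{-3}$ and $\int\nabla\vartheta=0$, it follows that
\begin{equation}\label{eq:local}
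  \bigl||F|-\lambda\bigr|+|G|+s|\nabla F|\leq C\eps .
\end{equation}

The functions $\Psi=\chi F^6$ and $A=6\chi F^5G$, taken to be zero where $\chi=0$, are single-valued and locally Lipschitz on $D$. Using $\db F=\partial G$, we find that
\[
  \db\Psi=\partial A+Y,\qquad\text{where}\quad
  Y=F^6\,\db\chi-6F^5G\,\partial\chi-30\chi F^4G\,\partial F .
\]
By~\eqref{eq:chi} and~\eqref{eq:local},
\begin{gather}
  \|A\|_{L^2(D)}\leq C\sqrt E,\qquad
  \int_D|Y|\leq C(ms+E/s)\leq C\sqrt{mE},\label{eq:AY}\\
  \int_D\bigl||\Psi|-\lambda^6\bigr|\leq C(E+R\sqrt E)\leq CR\sqrt E.\label{eq:modulus}
\end{gather}

We now choose a test function. Let $D_0=B(0,R/8)$. Let $h$ vanish outside $D_0$, and satisfy $|h|=1$ and $h\Psi=|\Psi|$ on $D_0$. Let $\nu$ be the uniform probability density on the annulus $R/2<|z|<3R/4$, and put
\[
  \kappa(z)=\frac1{\pi z}\Bigl(1-\int_{B(0,|z|)}\nu\Bigr),\qquad w=h*\kappa .
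\]
In the sense of distributions, $\db\kappa$ is the unit mass at $0$ minus $\nu$. Hence $\db w=h-h*\nu$. The function $w$ vanishes outside $B(0,7R/8)$, and $|w|\leq\|\kappa\|_1\leq2R$. By Plancherel's theorem, $\|\partial w\|_2=\|\db w\|_2\leq CR$. Integrating by parts and using~\eqref{eq:AY}, we get
\begin{equation}\label{eq:above}
  \Bigl|\int\Psi\,\db w\Bigr|=\Bigl|\int A\,\partial w-\int Yw\Bigr|\leq CR\sqrt{mE}.
\end{equation}

On the other hand, $h*\nu$ vanishes on $B(0,3R/8)$, is bounded by $1$, and has $L^1$-norm at most $\area(D_0)$. So by~\eqref{eq:modulus},
\begin{align*}
  \Bigl|\int\Psi\,\db w\Bigr|
  &\geq\int_{D_0}|\Psi|-\int|\Psi|\,|h*\nu|\\
  &\geq\area(D_0)\bigl(\lambda(R/8)^6-\lambda(3R/8)^6\bigr)-CR\sqrt E\\
  &=cR^2-CR\sqrt E .
\end{align*}
Comparing this with~\eqref{eq:above} gives $\sqrt{mE}\geq cR$. The last assertion follows from the inequality between the arithmetic and geometric means.
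\end{proof}

\section{Nets of small distortion}\label{sec:nets}

We now construct nets of distortion $O(R)$. The lattice directions are made to turn along the boundaries of a laminar family of squares. Small squares have a large total perimeter, but the turning angle along their sides is tiny, and a boundary with a tiny angle needs only a few defects. This last idea is due to Read and Shockley~\cite{RS50}. The function $\alpha$ below is a standard piecewise affine substitute for a primitive of a vector field (compare~\cite{Alb91}), and the rounding in Step~2 is systematic sampling.

\begin{lemma}\label{lem:construction}
For every large $R$, there is a $(\frac34,\frac34)$-net $P$ on $S_R$ with $E(P)\leq CR$.
\end{lemma}

\begin{proof}
Let $L$ be the power of $2$ with $6R\leq L<12R$, and let $V=\{-L/2,\dots,L/2-1\}^2$, regarded as a subset of the $z$-plane. The \emph{blocks} are $V$ and the sets obtained from it by repeated division into four equal squares, down to single points. A block of \emph{side} $t$ has $t^2$ points. For $x\in V$, put $\sigma_x=x+[0,1]^2$. We call $\sigma_x$ a \emph{tile} if its four corners lie in $V$, and then let $t(x)$ be the side of the smallest block containing them. At most $2L^2/t$ tiles have $t(x)=t$. We cut every tile into two triangles by a diagonal. On the tiles, $c\leq\lambda\leq1$.

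\smallskip\noindent\emph{Step 1: the directions.}
Let $\omega=(-\partial_2\log\lambda,\ \partial_1\log\lambda)$, so that $|\omega|\leq C/R$ and $|\nabla\omega|\leq C/R^2$. In each block $Q$ choose a point $x_Q$, and put $\omega_Q=\omega(x_Q)$. Write $Q^+$ for the parent of $Q$, with the convention $\omega_{V^+}=0$. For $x\in V$, define
\[
  \alpha(x)=\sum_{Q\ni x}(\omega_Q-\omega_{Q^+})\cdot(x-x_Q),
\]
and extend $\alpha$ linearly over each triangle.

Let $y,y'$ be corners of a tile $\sigma_x$, and let $Q$ be the smallest block containing all its corners. The block $Q$ and its ancestors contribute $\omega_Q\cdot(y'-y)$ to $\alpha(y')-\alpha(y)$. A smaller block of side $t$ containing $y$ or $y'$ contributes $O(t^2/R^2)$. Also, $|\omega-\omega_Q|\leq Ct(x)/R^2$ on $\sigma_x$. Hence
\begin{equation}\label{eq:alpha}
  |\nabla\alpha-\omega|\leq Ct(x)^2/R^2\quad\text{on }\sigma_x .
\end{equation}

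The complex $1$-form $\beta=\lambda e^{i\alpha}dz$ maps each tangent plane of $S$ isometrically to $\CC$. Since $2|\db(\log\lambda+i\alpha)|=|\nabla\alpha-\omega|$, Stokes' theorem shows that $b(x)=\int_{\partial\sigma_x}\beta$ satisfies $|b(x)|\leq Ct(x)^2/R^2$. Put $b(x)=0$ if $\sigma_x$ is not a tile. We claim that, for every power of two $u\leq L$,
\begin{equation}\label{eq:sparse}
  \sum_{Q\text{ of side }u}\min\Bigl\{1,\sum_{x\in Q}|b(x)|\Bigr\}\leq\frac{CR}{\sqrt u}.
\end{equation}
Let $t_0=R/\sqrt u$. The sum of $|b(x)|$ over the tiles with $t(x)=t$ is $O(t)$, so the tiles with $t(x)\leq t_0$ contribute $O(t_0)$. The other tiles lie in $O(L/t_0)$ rows and columns. These meet $O(L^2/(t_0u))=O(t_0)$ blocks of side $u$, which proves~\eqref{eq:sparse}.

\smallskip\noindent\emph{Step 2: rounding.}
Order $V$ as $x_1,x_2,\dots$ so that every block is an interval. For each of the two coordinates of $b$ in the basis $1,e^{i\pi/3}$, let $s_0=0,s_1,s_2,\dots$ be its partial sums. Replace its value at $x_l$ by $\lfloor s_l+\xi\rfloor-\lfloor s_{l-1}+\xi\rfloor$, where $\xi$ is uniformly distributed in $[0,1)$. This gives a random function $N\colon V\to\Lambda$.

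If a coordinate of $b$ sums to $a$ over a block, then the rounding error on that block has mean square $\{a\}(1-\{a\})\leq\min\{1,|a|\}$, where $\{a\}$ is the fractional part. Write
\[
  g=N-b,\qquad g(Q)=\sum_{x\in Q}g(x),\qquad
  \Gamma_u^2=\sum_{Q\text{ of side }u}|g(Q)|^2 .
\]
By~\eqref{eq:sparse}, the expectation of $\Gamma_u$ is at most $C\sqrt R\,u^{-1/4}$. We can therefore fix $\xi$ so that
\begin{equation}\label{eq:Gamma}
  \sum_u\Gamma_u\leq C\sqrt R .
\end{equation}

\smallskip\noindent\emph{Step 3: absorbing the rounding error.}
We find a complex function $W$ on the oriented edges of $\ZZ^2$, with $\|W\|_2\leq C\sqrt R$, whose circulation around $\sigma_x$ is $g(x)$ for every $x\in V$.

Suppose first that a function $g'$ is supported on a block of side $u$ and has sum zero. Then it is the circulation of a function bounded by $2u\max|g'|$ and supported on the edges between the squares $\sigma_x$ of that block. Indeed, partial sums along the rows, placed on the vertical edges, produce $g'$ minus its row averages. Partial sums along the columns, placed on the horizontal edges, produce the row averages.

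Let $g_u$ be obtained by averaging $g$ over each block of side $u$, so that $g=g_L+\sum_{u\geq2}(g_{u/2}-g_u)$. On a block $Q$ of side $u$, the function $g_{u/2}-g_u$ has sum zero and is bounded by $Cu^{-2}\max|g(Q')|$, where $Q'$ runs over the children of $Q$. Treating the blocks separately, we see that $g_{u/2}-g_u$ is the circulation of a function of $\ell^2$-norm at most $C\Gamma_{u/2}$. The constant $g_L$ is produced by partial sums along the rows, with norm at most $C\Gamma_L$. Adding these functions and using~\eqref{eq:Gamma} gives $W$.

For a tile $\sigma_x$, let
\[
  \eta(x)=\frac1R+\frac{t(x)^2}{R^2}+|N(x)|+\max_{e\subset\partial\sigma_x}|W(e)| .
\]
We have $\sum_xt(x)^4/R^4\leq CR$ and $\|N\|_2\leq\|b\|_2+\Gamma_1\leq C\sqrt R$. Therefore
\begin{equation}\label{eq:eta}
  \sum_x\eta(x)^2\leq CR .
\end{equation}

\smallskip\noindent\emph{Step 4: the points.}
The circulation of $e\mapsto\int_e\beta+W(e)$ around a tile $\sigma_x$ is $N(x)\in\Lambda$. So these numbers are the increments of a map $\varphi\colon V\to\CC/\Lambda$. On each tile with $N(x)=0$, use the increments to lift the four corner values to $\CC$, and interpolate linearly over the two triangles. This extends $\varphi$ continuously to the union of these tiles. By~\eqref{eq:alpha}, on such a tile $\beta$ varies by $O(\eta(x))$, and $d\varphi=\beta+O(\eta(x))$.

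For $y$ in the hemisphere $|z|\leq2R$, let $\eps(y)$ be the maximum of $\eta$ over the tiles meeting the spherical disc $B(y,10)$. Let $\eps_0$ be a small absolute constant. If $\eps(y)\leq\eps_0$, then $N=0$ on these tiles, so $\varphi$ lifts to a map $\Phi\colon B(y,10)\to\CC$. Its differential is within $O(\eps(y))$ of the constant form $\beta_y$. Hence $\Phi$ changes distances by a factor $1+O(\eps(y))$, and we choose $\eps_0$ so that this factor lies between $0.99$ and $1.01$. In particular, the image of a disc of radius $0.6$ in $B(y,10)$ contains a disc of radius $0.59>1/\sqrt3$, and so contains a point of $\Lambda$.

Let $P_0$ consist of the points $y$ of the hemisphere, at distance at least $1$ from the equator, with $\eps(y)\leq\eps_0$ and $\varphi(y)=0$, together with their mirror images in the equator. Extend $\eps$ to $S$ by the same reflection. The points of $P_0$ are at distance at least $3/4$ from each other. Let $P\supseteq P_0$ be maximal with this property; then $P$ is a $(\frac34,\frac34)$-net.

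Call $p\in P$ \emph{safe} if it is at distance at least $6$ from the equator and $\eps\leq\eps_0$ on $B(p,5)$. By~\eqref{eq:eta}, all but $O(R)$ points are safe. If $p$ is safe, then every point of $B(p,4)$ is within distance $0.6$ of $P_0$, so $P\cap B(p,4)\subseteq P_0$. A neighbour $q$ of $p$ has $d(p,q)\leq3/2$, so $\Phi(p)$ and $\Phi(q)$ are distinct lattice points at distance less than $\sqrt3$. They are thus at distance $1$, and $d(p,q)=1+O(\eps(p))$. By~\eqref{eq:eta} again, $E(P)\leq CR$.
\end{proof}

By~\eqref{eq:count}, the size of this net is known only up to $O(R^{3/2})$. We need to control it more precisely.

\begin{theorem}\label{thm:nets}
Let $n$ be large and $4\pi R^2=a_0n$. There is a net $P$ on $S_R$, with absolute constants $\delta$ and $\rho$, such that $n-CR\leq|P|\leq n$ and $E(P)\leq CR$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:construction} to the spheres of radii $R\pm J\sqrt R$, and rescale the resulting nets to nets $P_\pm$ on $S_R$. If the constant $J$ is large enough, then $|P_-|\leq n\leq|P_+|$ by~\eqref{eq:count}. Rescaling changes lengths by a factor $1+O(R^{-1/2})$, so $E(P_\pm)\leq CR$.

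Fix a pole. For an integer $r$, let $P_r$ consist of the points of $P_+$ at distance less than $r$ from the pole, and the points of $P_-$ at distance at least $r+1$ from it. These sets are nets with uniform constants. Two neighbours in $P_r$ are neighbours in $P_+$ or in $P_-$, unless they lie within a bounded distance of the seam. So $E(P_r)\leq CR$. As $r$ increases, $P_r$ passes from $P_-$ to $P_+$, and its size changes by $O(R)$ at each step. Some $P_r$ therefore has the required size.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Put $\mu=\gamma_6a_0$, where $\gamma_6=5/(18\sqrt3)$. The \emph{excess} of a net $P$ is
\[
  X(P)=\int_Sd(x,P)^2\,dx-2\mu\area(S)+\mu a_0|P| .
\]
We compare it with the distortion by a quantitative form of Fejes T\'oth's argument for sums of moments~\cite{FT72}. Other stability versions of that argument are given in~\cite{BPT14,GFT01,Gru01}.

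Fix a small $\eps_1>0$. A convex polygon $\Pi$ is \emph{nearly regular} if it is a hexagon whose vertices are within $\eps_1$ of the respective vertices of a regular hexagon of inradius $1/2$ centred at the origin. In that case put $\dev\Pi=\sum_i(h_i-1/2)^2$, where $h_1,\dots,h_6$ are the distances from the origin to its sides. Otherwise put $\dev\Pi=1$.

\begin{lemma}\label{lem:dev}
Every net satisfies $k(P)+E(P)\leq C\bigl(1+\sum_p\dev\Pi_p\bigr)$.
\end{lemma}

\begin{proof}
The bound on $k(P)$ is immediate. Suppose that $\Pi_p$ is nearly regular and that the cells of $p$ and $q$ share a side. The corresponding side of $\Pi_p$ is at distance $d(p,q)/2+O(R^{-2})$ from the origin, so $(d(p,q)-1)^2\leq C(\dev\Pi_p+R^{-4})$.

If two cells share only a vertex, then at least four cells meet there, and one of them has an angle of at most $\pi/2$. Thus every remaining pair of neighbours lies within a bounded distance of a cell which is not nearly regular. Each such cell accounts for $O(1)$ bounded terms of $E(P)$.
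\end{proof}

\begin{lemma}\label{lem:excess}
Every net satisfies
\[
  c\bigl(k(P)+E(P)\bigr)-C\leq X(P)\leq C\bigl(E(P)+1\bigr).
\]
\end{lemma}

\begin{proof}
For $\Pi=\Pi_p$ with $j$ sides and area $a$, let
\[
  Z(\Pi)=\int_\Pi|x|^2\,dx-2\mu a+\mu a_0+\frac{\mu^2}{25}(j-6).
\]
By Lemma~\ref{lem:euler}, $\sum_pZ(\Pi_p)\leq X(P)+O(1)$. So the lower bound will follow from Lemma~\ref{lem:dev} once we show that $Z(\Pi)\geq c\dev\Pi$. Lemma~\ref{lem:moment} gives
\begin{equation}\label{eq:Z}
  Z(\Pi)\geq\gamma_j\Bigl(a-\frac\mu{\gamma_j}\Bigr)^2
  +\mu^2\Bigl(\frac1{\gamma_6}-\frac1{\gamma_j}+\frac{j-6}{25}\Bigr).
\end{equation}
To three decimal places, the values of $1/\gamma_j$ for $j=3,\dots,7$ are $5.196$, $6.000$, $6.178$, $6.235$ and $6.258$. Also $1/\gamma_j\leq2\pi$ for all $j$, since a disc has the least moment for its area. Hence $Z(\Pi)\geq\mu^2/100$ if $j\neq6$.

Now let $j=6$. Convex sets of bounded diameter which contain the origin and have at most six vertices form a compact family. By Lemma~\ref{lem:moment}, the sum of the first three terms of $Z$ is non-negative on this family, and vanishes only at the centred regular hexagons of area $a_0$. So $Z(\Pi)\geq c$ unless $\Pi$ is nearly regular.

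If $\Pi$ is nearly regular, cut it into twelve right triangles by joining the origin to its vertices and dropping perpendiculars to its sides. Let $a_i$ be their areas and $\theta_i$ their angles at the origin. The $i$th triangle has moment $a_i^2/\psi(\theta_i)$, where
\[
  \psi(\theta)=\frac1{\cot\theta+\frac13\tan\theta}=\frac{3\sin2\theta}{2(2+\cos2\theta)} .
\]
Since $12\psi(\pi/6)=1/\gamma_6$, we have
\[
  Z(\Pi)=\sum_i\frac{(a_i-\mu\psi(\theta_i))^2}{\psi(\theta_i)}
  +\mu^2\sum_i\bigl(\psi(\pi/6)-\psi(\theta_i)\bigr).
\]
The $\theta_i$ have mean $\pi/6$, and $\psi''(\theta)=12\sin2\theta\,(\cos2\theta-1)/(2+\cos2\theta)^3$ is negative near $\pi/6$. So the second sum is at least $c\sum_i(\theta_i-\pi/6)^2$, and consequently
\[
  Z(\Pi)\geq c\sum_i\bigl((\theta_i-\pi/6)^2+(a_i-a_0/12)^2\bigr).
\]
The distances from the origin to the sides are $\sqrt{2a_i\cot\theta_i}$, so $Z(\Pi)\geq c\dev\Pi$.

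For the upper bound, let $\Delta$ be a plane triangle with sides $\ell_1,\ell_2,\ell_3$, and let $I(\Delta)$ be the integral over $\Delta$ of the squared distance to the nearest vertex. Near $(1,1,1)$, the quantities $I(\Delta)$ and $\area(\Delta)$ are smooth symmetric functions of the sides, homogeneous of degrees $4$ and $2$. At $(1,1,1)$ they equal $\mu a_0/2$ and $a_0/2$. By symmetry and Euler's identity, the gradient of $I-2\mu\area$ vanishes there. Thus, for triangles of bounded size,
\[
  I(\Delta)\leq2\mu\area(\Delta)-\tfrac12\mu a_0+C\sum_i(\ell_i-1)^2 .
\]
Summing over the $2|P|-4$ triangles of $K$ completes the proof.
\end{proof}

Call $f\colon[0,\pi]\to[0,\infty]$ \emph{admissible} if it is continuous and non-decreasing, and $f(t)=t^2+O(t^4)$ as $t\to0$. Let $M_f(n)$ be the minimum of $\int_{S_1}f(d(x,P))\,dx$ over all sets $P$ of at most $n$ points on the unit sphere. The minimum is attained, by compactness and Fatou's lemma. From now on, constants may depend on $f$.

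We rescale to the sphere $S_R$ with $4\pi R^2=a_0n$, and put $f_R(t)=R^2f(t/R)$. The \emph{cost} of a set $P\subset S_R$ is $\int_Sf_R(d(x,P))\,dx$, so the minimum cost is $R^4M_f(n)$. Note that $f_R(t)=t^2+O(R^{-2})$ for bounded $t$. The next lemma is of a known type~\cite{Gru04}; we prove it in the form we need.

\begin{lemma}\label{lem:delone}
There are $\delta,\rho>0$ such that, for all large $n$, every set $P$ of minimum cost is a $(\delta,\rho)$-net with exactly $n$ points.
\end{lemma}

\begin{proof}
A maximal set with pairwise distances at least $2$ has at most $n$ points, so $P$ has cost $O(n)$. For any fixed $r$ and all large $n$, the set $U=\{y:d(y,P)>r\}$ therefore has area $O(n/r^2)$. By averaging, some $x\in S$ satisfies $\area(U\cap B(x,11r))\leq C_0$, where $C_0$ does not depend on $r$. Fix $r$ with $3r^2>C_0$. Then $U\cap B(x,11r)$ contains no disc of radius $r$, so $d(y,P)\leq2r$ for all $y\in B(x,10r)$.

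Take $p\in P$ within distance $2r$ of $x$. Its cell is connected, so it lies within distance $2r$ of $p$. By considering a point at distance $5r$ from $p$, we see that another point of $P$ lies within distance $7r$ of $p$. Hence deleting $p$ increases the cost by $O(1)$. If $d(y,P)\geq\rho\geq2$, then adding $y$ afterwards decreases the cost by at least $3(f_R(\rho-1)-f_R(1))$. For a large constant $\rho$, this contradicts minimality. So every point is within distance $\rho$ of $P$.

Since $\pi/4<a_0$, some point $y$ has $d(y,P)\geq1/2$. Adding it decreases the cost by at least $\area(B(y,1/8))(f_R(3/8)-f_R(1/8))\geq c$, so $|P|=n$. If two points of $P$ are at distance $t\leq1$, then deleting one of them increases the cost by $O(t+R^{-2})$. We could then add $y$, so $t$ is bounded below.
\end{proof}

\begin{theorem}\label{thm:moments}
If $f$ is admissible, then
\[
  M_f(n)=\frac{40\pi^2}{9\sqrt3\,n}+\Theta(n^{-3/2})
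\]
as $n\to\infty$, and every set attaining $M_f(n)$ has $\Theta(\sqrt n)$ Voronoi cells which are not hexagons.
\end{theorem}

\begin{proof}
The cost of a net $P$ on $S_R$ is
\[
  \mu a_0n+X(P)+\mu a_0(n-|P|)+O(1).
\]
By Theorem~\ref{thm:nets} and Lemma~\ref{lem:excess}, the minimum cost is at most $\mu a_0n+CR$. Let $P$ be a set of minimum cost. By Lemma~\ref{lem:delone} it is a net with $n$ points, so $X(P)\leq CR$. Lemma~\ref{lem:excess} gives $k(P)+E(P)\leq CR$. Theorem~\ref{thm:moats} now gives $k(P)\geq cR$, and Lemma~\ref{lem:excess} gives $X(P)\geq cR$.

Thus $k(P)=\Theta(R)$ and $R^4M_f(n)=\mu a_0n+\Theta(R)$. Finally, $R=\Theta(\sqrt n)$ and $\mu a_0n/R^4=16\pi^2\gamma_6/n=40\pi^2/(9\sqrt3\,n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:lindelof}, we need only consider polyhedra circumscribed about the unit ball. These have $V=A/3$, so their isoperimetric quotient is $9A$. Let $P$ be the set of points where the faces touch the ball. Radial projection takes the faces to the Voronoi cells of $P$, and
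\[
  A=\int_{S_1}\sec^3d(x,P)\,dx .
\]
Conversely, every finite set $P$ which is not contained in a closed hemisphere arises in this way. Let $f(t)=\frac23(\sec^3t-1)$ for $t<\pi/2$, and $f(t)=\infty$ otherwise. Then $f$ is admissible, and for large $n$ we have $q_n=36\pi+\frac{27}2M_f(n)$. Both assertions follow from Theorem~\ref{thm:moments}. A medial polyhedron has only twelve faces which are not hexagons, so it cannot be optimal.
\end{proof}

\section{Consequences for quantisation, mean width and packing}\label{sec:consequences}

The \emph{quantisation problem} asks for $n$ points which minimise the mean squared distance from a random point to the nearest of them. A closely related problem asks for the inscribed polyhedron with $n$ vertices and the largest mean width. The leading terms are classical in both cases (see~\cite{FT72,Gru04}), and Theorem~\ref{thm:moments} gives the order of the next term.

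\begin{corollary}
For sets $P$ of $n$ points on the unit sphere, as $n\to\infty$:
\begin{enumerate}
\item the least mean value of $d(x,P)^2$ is $10\pi/(9\sqrt3\,n)+\Theta(n^{-3/2})$;
\item the largest mean width of the convex hull of $P$ is $2-10\pi/(9\sqrt3\,n)-\Theta(n^{-3/2})$.
\end{enumerate}
In both cases, every extremal set has $\Theta(\sqrt n)$ Voronoi cells which are not hexagons.
\end{corollary}

\begin{proof}
For (1), take $f(t)=t^2$ and divide by $4\pi$. The mean width in (2) is $\frac1{2\pi}\int_{S_1}\cos d(x,P)\,dx$, so take $f(t)=2-2\cos t$.
\end{proof}

The \emph{Tammes problem} asks for the largest number $d_n$ such that the unit sphere contains $n$ points at pairwise distances at least $d_n$. Fejes T\'oth's bound~\cite{FT72} has the form $d_n\leq(8\pi/\sqrt3)^{1/2}n^{-1/2}-\Theta(n^{-3/2})$, and its leading term is correct by a theorem of Habicht and van der Waerden~\cite{HW51}. The moat inequality improves the second term by a factor of order $\sqrt n$.

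\begin{corollary}\label{cor:tammes}
There is a constant $c>0$ such that, for all large $n$,
\[
  d_n\leq\Bigl(\frac{8\pi}{\sqrt3}\Bigr)^{1/2}n^{-1/2}-\frac cn .
\]
\end{corollary}

\begin{proof}
Rescale an extremal set to the sphere of radius $R=1/d_n$, and extend it to a $(1,1)$-net $P$. Each polygon $\Pi=\Pi_p$ contains the disc of radius $1/2$ about the origin. So if it has $j$ sides, its area $a$ is at least $\frac j4\tan\frac\pi j$, with equality only for a circumscribed regular polygon. We claim that
\[
  a-a_0+0.03(j-6)\geq c\dev\Pi .
\]
To three decimal places, the lower bounds on $a$ for $j=3,\dots,8$ are $1.299$, $1.000$, $0.908$, $0.866$, $0.843$ and $0.828$, and always $a>\pi/4>0.785$. This proves the claim for $j\neq6$. For hexagons which are not nearly regular, it follows by compactness. If $\Pi$ is nearly regular, move its sides inwards until they touch the disc. The area falls by at least $c\sum_i(h_i-1/2)\geq c\dev\Pi$, and remains at least $a_0$. This proves the claim.

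Summing over $P$ and using Lemma~\ref{lem:euler}, Lemma~\ref{lem:dev} and Theorem~\ref{thm:moats}, we obtain
\[
  4\pi R^2-a_0n\geq4\pi R^2-a_0|P|\geq c\bigl(k(P)+E(P)\bigr)-C\geq cR .
\]
Hence $R\geq\sqrt{a_0n/(4\pi)}+c$, which gives the stated bound.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Our arguments determine orders of magnitude, but not constants. We do not know whether
\[
  n^{3/2}\bigl(q_n-36\pi-20\sqrt3\,\pi^2/n\bigr)
\]
converges. Nor have we computed a value of $n$ beyond which Goldberg's conjecture always fails.

We do not claim that Corollary~\ref{cor:tammes} is sharp. A packing pays for a small strain linearly rather than quadratically, so the nets of Section~\ref{sec:nets} do not give a matching bound.

Finally, Theorem~\ref{thm:moats} applies to every net, whatever its origin. It shows that any family of nets with $n$ points and distortion $O(\sqrt n)$ has at least $c\sqrt n$ irregular cells. To apply it to points minimising the Coulomb or logarithmic energy, as in~\cite{BNT00}, one would need an analogue of Lemma~\ref{lem:excess} for these energies, which we do not have.

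\end{document}
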